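\documentclass[11pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm,mathrsfs}
\usepackage[margin=1.1in]{geometry}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{coro}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}
\numberwithin{equation}{section}

\newcommand{\Z}{\mathbb Z}
\newcommand{\C}{\mathbb C}
\newcommand{\kk}{\Bbbk}
\newcommand{\g}{\mathfrak g}
\newcommand{\cA}{\mathcal A}
\newcommand{\cD}{\mathcal D}
\newcommand{\cF}{\mathcal F}
\newcommand{\cG}{\mathcal G}
\newcommand{\cK}{\mathcal K}
\newcommand{\cL}{\mathcal L}
\newcommand{\cM}{\mathcal M}
\newcommand{\cO}{\mathcal O}
\newcommand{\cP}{\mathcal P}
\newcommand{\cT}{\mathcal T}
\newcommand{\cV}{\mathcal V}
\newcommand{\cX}{\mathcal X}
\newcommand{\cY}{\mathcal Y}
\newcommand{\cZ}{\mathcal Z}
\newcommand{\RG}{\mathrm R\Gamma}
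\newcommand{\Pol}{\mathrm{Pol}}
\newcommand{\ber}{\mathrm{ber}}
\newcommand{\uRep}{\underline{\mathrm{Rep}}}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\RHom}{RHom}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\Rep}{Rep}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\Coind}{Coind}

\title[Walled Brauer algebras and two-term complexes]{Walled Brauer algebras, general linear Lie superalgebras\\ and the moduli stack of two-term complexes}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We show that the moduli stack $\cP_\delta$ of two-term perfect complexes of rank $\delta\in\Z$ serves as a classifying stack for Deligne's $GL_\delta$. Over any field, the derived endomorphism algebras of the mixed tensor powers of the universal complex are the walled Brauer algebras $\mathscr B_{r,t}(\delta)$, for all $r$ and $t$. Every perfect complex of finite amplitude on $\cP_\delta$ is built from derived Schur functors of the universal complex, their duals and powers of its determinant. Over $\C$, such complexes form a category with a semiorthogonal decomposition into copies of the derived category of the abelian envelope of $\uRep(GL_\delta)$, and the envelope itself is cut out by a purity condition. The complexes supported on the stratum with Betti numbers $(m,n)$ form the derived category of $GL(m|n)$. This realizes Kac modules, level two walled Brauer algebras and highest weight vectors geometrically. Self-dual complexes give parallel descriptions of Brauer algebras and their Deligne categories.
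\end{abstract}

\maketitle

\section{Introduction}

Building on work of Brundan and Stroppel \cite{BS1}, Rui and Su \cite{RS1,RS2} studied the $\mathfrak{gl}_{m|n}$-module $M^{rt}_{pq}=V^{\otimes r}\otimes K_{\lambda_{pq}}\otimes (V^*)^{\otimes t}$, where $V$ is the natural module and $K_{\lambda_{pq}}$ is a typical Kac module. They proved that a level two walled Brauer algebra $\mathscr B_{2,r,t}$ maps onto its endomorphism algebra, that this map is bijective precisely when $r+t\le\min\{m,n\}$, and that the spaces of highest weight vectors are then cell modules. If the Kac module is omitted, the same role is played by the walled Brauer algebra $\mathscr B_{r,t}(\delta)$ with $\delta=m-n$, which acts faithfully precisely when $r+t<(m+1)(n+1)$ \cite{BS2}. So each supergroup sees only finitely many of these algebras faithfully. In positive characteristic even surjectivity can fail \cite{CEKO}.

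All the algebras $\mathscr B_{r,t}(\delta)$ occur together in Deligne's category $\uRep(GL_\delta)$ \cite{D,CW} and in its abelian envelope $\cA_\delta$, which Entova-Aizenbud, Hinich and Serganova \cite{EHS} constructed as a limit of categories of $GL(m|n)$-modules. The tensor category $\cA_\delta$ is not the category of representations of any supergroup. One may still ask for a single space whose sheaves are the objects of $\cA_\delta$, with their usual tensor product, and in which all the supergroups $GL(m|n)$ with $m-n=\delta$ can be seen.

We show that the moduli stack $\cP_\delta$ of two-term perfect complexes of rank $\delta$, taken up to quasi-isomorphism \cite{TV}, is such a space. Let $\cV$ be the universal complex on $\cP_\delta$, and put $\cL=\det\cV$ and $\cV^{rt}=\cV^{\otimes r}\otimes(\cV^\vee)^{\otimes t}$. Our first result is a Schur--Weyl duality with no restriction on $r$, $t$ or the ground field (Corollary~\ref{wb}):
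$$\RHom_{\cP_\delta}(\cV^{rt},\cV^{rt})\cong\mathscr B_{r,t}(\delta).$$

A perfect complex on $\cP_\delta$ is an operation which attaches a perfect complex to every two-term complex over every ring, compatibly with base change and quasi-isomorphisms. Let $\cD_\delta$ be the category of those operations whose values have bounded length. The main result, Theorem~\ref{main}, determines $\cD_\delta$ over any field. Over $\C$ it is a semiorthogonal decomposition
$$\cD_\delta=\big\langle\, D^b(\cA_\delta)\otimes\cL^{k}\ \big|\ k\in\Z\,\big\rangle .$$
No polynomiality or growth condition is imposed on the operations; it is a consequence of the bound on the length. Thus Deligne's category classifies operations on two-term complexes in the way that Schur functors classify operations on vector bundles. The category $\cA_\delta$ is recovered inside $\cD_\delta$ by a condition on the weights of the fibres (Corollary~\ref{pure}).

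The stack $\cP_\delta$ is stratified by the Betti numbers $(m,n)$ of a complex. Over $\C$, we prove that the quasi-coherent complexes supported on one stratum form the derived category of $GL(m|n)$ (Theorem~\ref{super}). Kac modules correspond to shifted irreducible vector bundles on the stratum. In this way $\mathscr B_{2,r,t}$ and the highest weight vectors of \cite{RS2} become spaces of morphisms between sheaves. Finally, we obtain the duality and the classification for orthogonal and symplectic three-term complexes of rank $\delta\ge0$ (Theorem~\ref{osp}). In the symplectic case the category of operations is exactly the bounded homotopy category of $\uRep(Sp_\delta)$.

It has long been known that a $\mathfrak{gl}_{m|n}$-module gives a $GL_m\times GL_n$-equivariant complex on a space of matrices; see Akin--Weyman \cite{AW}, Duflo--Serganova \cite{DS} and Sam \cite{Sa}. Kapranov and Pimenov \cite{KP} related $\mathfrak{gl}_{m|n}$ to derived varieties of complexes. These works fix the terms of the complex, whereas here quasi-isomorphic complexes are identified. Derived Schur functors were developed by Illusie \cite{I} and Jiang \cite{Ji}, and operations on modules in characteristic zero were studied by Brandenburg \cite{Br}. Our proofs use the flip from mixed to ordinary tensor powers, as in \cite{BS2,RS2}, and the removal of closed subsets of large codimension, as in \cite{Tot}. Lemma~\ref{tower} is in the spirit of the Babylonian tower theorem \cite{BV}. We do not treat non-integral $\delta$, or complexes of arbitrary length.

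The paper is arranged as follows. In section~2 we compare $\cP_\delta$ with spaces of matrices. Section~3 contains the duality and section~4 the classification. In section~5 we describe the strata by supergroups. Self-dual complexes are treated in section~6.

\section{The stack of two-term complexes}

Throughout, $\kk$ is a field, rings are commutative $\kk$-algebras, and $\delta\in\Z$. The letters $m,n$ denote non-negative integers with $m-n=\delta$. In this section we reduce cohomology on $\cP_\delta$ to cohomology on spaces of $n\times m$ matrices.

A stack is an \'etale sheaf of $\infty$-groupoids, and Artin stacks may be higher stacks. For a stack $\cX$, the category $D(\cX)$ is the limit of the derived $\infty$-categories $D(R)$ over all maps $\Spec R\to\cX$. For an Artin stack it suffices to use smooth maps \cite[Chapter~3]{GR}. All functors are derived, and we often omit pullback symbols. A perfect complex has \emph{amplitude} in $[a,b]$ if the cohomology of each of its fibres lies in degrees $a,\dots,b$. It is \emph{bounded} if such $a,b$ exist. We use standard facts on good filtrations from \cite[II.4]{Ja}.

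\begin{definition}
Let $\cP_\delta(R)$ be the $\infty$-groupoid of perfect complexes over $R$ of amplitude in $[0,1]$ and rank $\delta$. Let $\cV$ be the universal complex on $\cP_\delta$ and $\cL=\det\cV$. Let $\cD_\delta\subset D(\cP_\delta)$ be the category of bounded perfect complexes.
\end{definition}

The stack $\cP_\delta$ is an Artin stack \cite{TV}. It is not quasi-compact, so boundedness is not automatic.

Let $\Pol$ be the category of strict polynomial functors of finite degree \cite{FS}. For a partition $\lambda$, write $S_\lambda$ for the Schur functor, so that $S_\lambda(\kk^m)$ is costandard or zero, and put $\Lambda^\lambda=\Lambda^{\lambda_1}\otimes\Lambda^{\lambda_2}\otimes\cdots$. The $\Lambda^\lambda$ generate $D^b(\Pol)$ and have no higher extensions with one another. A complex $U=[P^0\to P^1]$ of finite projective modules corresponds under Dold--Kan to a cosimplicial module $U^\bullet$ with $U^i=P^0\oplus(P^1)^{\oplus i}$. For $\Phi\in\Pol$, let $\Phi(U)$ be the normalized complex of $\Phi(U^\bullet)$. This is dual to the usual left derived construction \cite{I,Ji}. It is functorial for $U$ in $D(R)$, commutes with base change, and has amplitude in $[0,\deg\Phi]$. It is exact in $\Phi$ and respects tensor products. So we have an exact functor
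\begin{equation}\label{pol}
D^b(\Pol)\longrightarrow\cD_\delta,\qquad\Phi\longmapsto\Phi(\cV).
\end{equation}

Put $H_m=\Hom(\kk^m,\kk^n)$, $G_0=GL_m\times GL_n$ and $\cX_m=[H_m/G_0]$. The tautological complex $[d:E\to E']$ defines a map $\cX_m\to\cP_\delta$. By a \emph{$z$-weight} we mean a weight for the centre of $GL_n$. The $z$-weights of $\kk[H_m]=S(\kk^m\otimes\kk^{n*})$ are non-positive, and only the constants have weight zero.

Let $\cY_m$ be the stack of triples $(U,E,\varphi)$, where $U$ is a point of $\cP_\delta$, $E$ is a vector bundle of rank $m$, and $\varphi:U\to E$ is a morphism in the derived category. Let $\rho:\cY_m\to\cP_\delta$ be the projection. Its fibre over $U=[P^0\to P^1]\in\cP_\delta(R)$ is
$$\big[\Hom(P^0,R^m)\,\big/\,\Hom(P^1,R^m)\rtimes GL_m\big],$$
so $\rho$ is smooth. The cone of $\varphi$ is a vector bundle $E'$ if and only if $\varphi$ is injective on $H^0$ of every fibre, and then $U=[E\to E']$. Hence $\cX_m$ is an open substack of $\cY_m$. In particular the maps $H_m\to\cP_\delta$ form a smooth cover, and $\cP_\delta$ and $\cY_m$ are smooth.

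\begin{lemma}\label{depth}
Let $\cG$ be a perfect complex on $\cY_m$ with amplitude in $[-a,\infty)$. Then $H^i(\cY_m,\cG)\to H^i(\cX_m,\cG)$ is bijective for $i<n-a$.
\end{lemma}

\begin{proof}
The spaces $H_{m'}\times\Hom(\kk^{m'},\kk^m)$ form a smooth cover of $\cY_m$. On such a space, the complement of $\cX_m$ is the locus where $(d,\varphi):\kk^{m'}\to\kk^{m'-\delta}\oplus\kk^m$ is not injective. This locus is empty or has codimension $n+1$. So on every smooth affine chart, the cohomology of $\cG$ with support in the complement lies in degrees $\ge n+1-a$. This property passes to the limit over all charts.
\end{proof}

For a finite-dimensional $GL_m$-module $M$, let $M(E)$ be the associated bundle on $\cY_m$.

\begin{lemma}\label{push}
Suppose that the centre of $GL_m$ acts on $M$ with weight $j$.
\begin{enumerate}
\item $\rho_*M(E)$ has a finite filtration with quotients $\RG(GL_m,M\otimes S_\lambda(\kk^{m*}))\otimes S_\lambda(\cV)$, where $\lambda$ runs over the partitions of $j$. It is zero if $j<0$.
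\item If $\Psi\in\Pol$ is homogeneous of degree at most $m$, then $\Psi(\varphi)$ induces an isomorphism $\Psi(\cV)\to\rho_*\Psi(E)$. In particular $\rho_*\cO=\cO$.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $U\in\cP_\delta(R)$. The stack of maps $U\to R^m$ is the realization of the simplicial affine space $\Hom(U^\bullet,R^m)$, so its complex of functions is $\bigoplus_l S^l(U\otimes\kk^{m*})$. Looking at the centre of $GL_m$, we see that the cohomology of $M(E)$ on the fibre of $\rho$ over $U$ is
\begin{equation}\label{fibre}
\RG\big(GL_m,\,M\otimes S^j(U\otimes\kk^{m*})\big),
\end{equation}
naturally in $(R,U)$. The Cauchy filtration \cite[III.1]{ABW} of $S^j(A\otimes B)$ has quotients $S_\lambda(A)\otimes S_\lambda(B)$ and is natural in $A$ and $B$. It gives \eqref{fibre} a filtration as in (1). Hence \eqref{fibre} commutes with base change and computes $\rho_*M(E)$.

Let $M=\Psi(\kk^m)$. For a vector space $A$, the module $S^j(A\otimes\kk^{m*})$ is dual to the value at $\kk^m$ of the projective object of $\Pol$ representing $\Psi\mapsto\Psi(A)$. For functors of degree at most $m$, extensions in $\Pol$ and in $GL_m$-modules agree \cite[Corollary~3.13]{FS}. So $\Psi(\varphi)$ identifies \eqref{fibre} with $\Psi(U)$ when $U$ is a projective module. Applying this to each $U^i$ proves (2).
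\end{proof}

For perfect $\cG$ on $\cP_\delta$ we have $\rho_*(M(E)\otimes\cG)=\rho_*M(E)\otimes\cG$. Thus, if $\cG$ has amplitude in $[-a,\infty)$, the two lemmas give
\begin{equation}\label{approx}
H^i(\cP_\delta,\cG)\cong H^i(\cX_m,\cG)\qquad\text{for } i<n-a.
\end{equation}

\section{Schur--Weyl duality for the universal complex}

In this section we compute all extensions between the mixed tensor powers of $\cV$.

\begin{theorem}\label{duality}
The functor \eqref{pol} is fully faithful.
\end{theorem}

\begin{proof}
Let $\Phi,\Psi\in\Pol$ be homogeneous, fix $i$, and take $m$ large. By Lemmas~\ref{push}\,(2) and \ref{depth}, composition with $\Psi(\varphi)$ gives
$$\Ext^i_{\cP_\delta}(\Phi(\cV),\Psi(\cV))\cong H^i(\cY_m,\Phi(\cV)^\vee\otimes\Psi(E))\cong H^i(\cX_m,\Phi(\cV)^\vee\otimes\Psi(E)).$$
On $\cX_m$, regard $\Phi(\cV)^\vee$ as a complex of equivariant $\kk[H_m]$-modules. All its $z$-weights are non-positive. Its part of weight zero is $\Phi(\kk^m)^*$, placed in degree zero and embedded by the dual of $\Phi(\varphi)$. Only this part has $GL_n$-cohomology, and $\RG(GL_n,\kk)=\kk$. So the last group is $\Ext^i_{GL_m}(\Phi(\kk^m),\Psi(\kk^m))$.

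Since $\Phi(\varphi)$ is natural in $\Phi\in D^b(\Pol)$, the resulting map from $\Ext^i_{\Pol}(\Phi,\Psi)$ to this group is evaluation at $\kk^m$. It is bijective by \cite[Corollary~3.13]{FS}.
\end{proof}

The object $\cV$ is dualizable of dimension $\delta$. So a walled Brauer diagram defines a morphism $\cV^{rt}\to\cV^{r't'}$, and a closed loop acts by $\delta$.

\begin{coro}\label{wb}
We have $\Ext^i(\cV^{rt},\cV^{r't'})=0$ for $i\ne0$, and the walled Brauer diagrams form a basis of $\Hom(\cV^{rt},\cV^{r't'})$. In particular $\End(\cV^{rt})\cong\mathscr B_{r,t}(\delta)$ for all $r,t\ge0$.
\end{coro}

\begin{proof}
Flipping the dual factors gives $\Ext^i(\cV^{rt},\cV^{r't'})\cong\Ext^i(\cV^{\otimes(r+t')},\cV^{\otimes(r'+t)})$ and turns diagrams into permutations. The $l$-th tensor power functor is projective in $\Pol$, with endomorphism algebra $\kk\mathfrak S_l$. Now apply Theorem~\ref{duality}.
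\end{proof}

\begin{definition}
Let $\mathrm{Til}_\delta$ consist of the summands of finite sums of the objects $\Lambda^\alpha(\cV)\otimes\Lambda^\beta(\cV)^\vee$. Let $\cT_\delta\subset\cD_\delta$ be the thick subcategory which they generate.
\end{definition}

Note that $\cT_\delta$ contains $\Phi(\cV)\otimes\Psi(\cV)^\vee$ for all $\Phi,\Psi\in\Pol$.

\begin{coro}\label{til}
There is an equivalence $K^b(\mathrm{Til}_\delta)\simeq\cT_\delta$. If $\kk$ has characteristic zero, then $\mathrm{Til}_\delta\simeq\uRep(GL_\delta)$ as symmetric monoidal categories.
\end{coro}

\begin{proof}
By the flip and Theorem~\ref{duality}, objects of $\mathrm{Til}_\delta$ have no extensions in non-zero degree. So the inclusion extends to a fully faithful functor from $K^b(\mathrm{Til}_\delta)$. Its image is thick because $K^b(\mathrm{Til}_\delta)$ is idempotent complete. In characteristic zero each $\Lambda^\alpha$ is a summand of a tensor power, and the second claim follows from Corollary~\ref{wb}.
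\end{proof}

\section{Classification of bounded perfect complexes}

The purpose of this section is to show that $\cT_\delta$ and $\cL$ account for all of $\cD_\delta$. For $\cF\in\cD_\delta$, let $\cF_m$ be its fibre at the origin of $H_m$. This is a complex of $G_0$-modules, and by its weights we mean the weights $(\lambda\,|\,\mu)\in\Z^m\times\Z^n$ of its cohomology. The weight of $\cL_m$ is $\ber=(1,\dots,1\,|\,{-1},\dots,-1)$. Write $\|\nu\|$ for the sum of the absolute values of the entries of $\nu$, and put
$$\Omega_e=\{\,k\,\ber+\nu\ :\ k\in\Z,\ |k|\le e,\ \|\nu\|\le e\,\}.$$

\begin{lemma}\label{tower}
For each $\cF\in\cD_\delta$ there is an $e$ such that the weights of $\cF_m$ lie in $\Omega_e$ for all large $m$.
\end{lemma}

\begin{proof}
Suppose that the amplitude of $\cF$ lies in an interval of length $\ell$. Let $c$ bound the norms of the weights of the finitely many $\cF_{m'}$ with $\min\{m',m'-\delta\}\le\ell+1$. Assume $s=\min\{m,n\}\ge\max\{1,|\delta|\}$, and let $(\lambda\,|\,\mu)$ be a weight of $\cF_m$. We claim that
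\begin{equation}\label{ineq}
|\lambda_1|+|\mu_1|+\sum_{i=2}^s|\lambda_i+\mu_i|\le c.
\end{equation}

Let $A\subset H_m$ be the space of matrices whose only possibly non-zero entries are the diagonal entries $x_2,\dots,x_s$. Let $\mathbb T=\{(t\,|\,t')\}$ be the diagonal torus of $G_0$, and let $\mathbb T_0$ be the subtorus given by $t_i=t_i'$ for $2\le i\le s$. As $\mathbb T_0$ acts trivially on $A$, the restriction of $\cF$ to $A$ splits according to its characters. Let $\cG$ be the summand belonging to $\chi=(\lambda\,|\,\mu)|_{\mathbb T_0}$.

The complex $\cG$ is non-zero and $\mathbb T$-equivariant, so its support is a non-empty union of coordinate subspaces. Take an irreducible component $\{x_i=0\text{ for } i\in J\}$. Over the regular local ring at its generic point, $\cG$ is a free complex of length at most $\ell$ with non-zero cohomology of finite length. The acyclicity lemma \cite{PS} gives $|J|\le\ell$.

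Let $x\in A$ have $x_i=0$ for $i\in J$ and $x_i=1$ otherwise. Then $\chi$ occurs in the fibre of $\cF$ at $x$. The complex $[x:\kk^m\to\kk^n]$ is $\mathbb T_0$-equivariantly quasi-isomorphic to the complex with zero differential obtained by deleting the pairs of basis vectors with $x_i=1$. This is the origin of $H_{m'}$, where $\min\{m',m'-\delta\}=|J|+1$. Hence $\chi$ is pulled back from a weight of $\cF_{m'}$. The pullback does not increase the norm, and \eqref{ineq} follows.

The inequality \eqref{ineq} also holds for all permutations of $\lambda$ and of $\mu$. So $|\mu_j|\le c$ for every $j$, and averaging gives
$$\sum_{i,j}|\lambda_i+\mu_j|\le c\max\{m,n\}\le 2cs.$$
Choose $j_0$ with $\sum_i|\lambda_i+\mu_{j_0}|\le 2cs/n$, and put $k=-\mu_{j_0}$. Then $\sum_i|\lambda_i-k|\le 2c$, and
$$m\sum_j|\mu_j+k|\le\sum_{i,j}\big(|\lambda_i+\mu_j|+|\lambda_i-k|\big)\le4cs.$$
Thus $e=6c$ works.
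\end{proof}

\begin{lemma}\label{devissage}
Let $\cG$ be a perfect complex on $\cX_m$ with amplitude in $(-\infty,a]$, whose fibre at the origin has weights in $\Omega_e$.
\begin{enumerate}
\item $H^i(\cX_m,\cG)=0$ for $i>a+c(e)$, where $c(e)$ depends only on $e$.
\item $\cG$ lies in the triangulated subcategory generated by the objects
\begin{equation}\label{gens}
\cL^k\otimes\Lambda^\alpha(\cV)\otimes\Lambda^\beta(\cV)^\vee\otimes\Lambda^\gamma(E)\otimes\Lambda^\eta(E)^\vee
\end{equation}
with $|k|\le e$ and $|\alpha|+|\beta|+|\gamma|+|\eta|\le e$.
\end{enumerate}
\end{lemma}

\begin{proof}
Regard $\cG$ as a complex of equivariant $\kk[H_m]$-modules. Let $w$ be the largest $z$-weight in its cohomology, and $\cG^w$ the part of that weight. Then $\cG^w$ maps isomorphically to the weight $w$ part of the fibre at the origin. So the fibre of the cone of $\cO\otimes\cG^w\to\cG$ has fewer $z$-weights. Repeating this, we see that $\cG$ is a finite iterated extension of objects $\cL^k\otimes L(\nu)[-j]$, where $j\le a$, $|k|\le e$, and $L(\nu)$ is the simple $G_0$-module of a dominant weight $\nu$ with $\|\nu\|\le e$.

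The dominant weights of norm at most $e$ form a lower set in the dominance order. Their number is at most the number $c(e)$ of quadruples of partitions of total size at most $e$.

By the Cauchy filtration, $\kk[H_m]$ has a good filtration. So $H^i(G_0,\kk[H_m]\otimes\nabla)=0$ for $i>0$ and every costandard module $\nabla$. The composition factors of $\nabla(\nu)/L(\nu)$ have highest weights below $\nu$. Induction on $\nu$ now proves (1).

There is a tensor product of exterior powers of $\kk^m$, $\kk^n$ and their duals, of total degree $\|\nu\|$, which has highest weight $\nu$ with multiplicity one. By induction on $\nu$, the bundle $\cO\otimes L(\nu)$ is therefore generated by the corresponding products for $E$ and $E'$ of total degree at most $e$. It remains to eliminate $E'$. The bundle $E$ is quasi-isomorphic to $[(d,-1):E\oplus E'\to E']$, which contains $\cV$ with quotient $E'$. So $\Lambda^l(E)$ has a filtration with quotients $\Lambda^i(\cV)\otimes\Lambda^{l-i}(E')$, $0\le i\le l$. By induction on $l$, the bundle $\Lambda^l(E')$ is generated by the $\Lambda^\alpha(\cV)\otimes\Lambda^\gamma(E)$ with $|\alpha|+|\gamma|=l$. This proves (2).
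\end{proof}

We can now remove the restriction on the degree in Lemma~\ref{depth}.

\begin{lemma}\label{exact}
Fix $\cG\in\cD_\delta$ and partitions $\gamma,\eta$, and put $N=\Lambda^\gamma(E)\otimes\Lambda^\eta(E)^\vee$. For all large $m$, the map $\RG(\cY_m,N\otimes\cG)\to\RG(\cX_m,N\otimes\cG)$ is an isomorphism.
\end{lemma}

\begin{proof}
By Lemma~\ref{depth}, it suffices to show that both sides vanish above a degree independent of $m$. For the right side this follows from Lemmas~\ref{tower} and \ref{devissage}\,(1). Taking $N=\cO$ and using \eqref{approx}, we deduce that $\RG(\cP_\delta,\cG')$ is bounded above for each $\cG'\in\cD_\delta$. Apply this to the finitely many $\cG'=S_\lambda(\cV)\otimes\cG$ with $|\lambda|=|\gamma|-|\eta|$. The claim for the left side then follows from Lemma~\ref{push}\,(1). Indeed, the $GL_m$-modules which occur there have good filtrations, and hence no higher cohomology.
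\end{proof}

\begin{theorem}\label{main}
Let $\kk$ be any field. The subcategories $\cT_\delta\otimes\cL^k$, $k\in\Z$, form a semiorthogonal decomposition of $\cD_\delta$. That is, they generate $\cD_\delta$ as a triangulated category, and
$$\RHom(\cT_\delta\otimes\cL^k,\cT_\delta\otimes\cL^l)=0\qquad\text{for } k<l.$$
\end{theorem}

\begin{proof}
The $z$-weight of $\cL$ is $-n$. So for $k>0$ and $n>|\alpha|$, all $z$-weights of the complex of $\kk[H_m]$-modules $\cL^k\otimes\Lambda^\alpha(\cV)\otimes\Lambda^\beta(\cV)^\vee$ are negative. It therefore has no cohomology on $\cX_m$, nor on $\cP_\delta$ by \eqref{approx}. Since $\cT_\delta$ is closed under duals and tensor products, this proves semiorthogonality.

Let $\cF\in\cD_\delta$, and choose $e$ by Lemma~\ref{tower}. The objects \eqref{gens} are defined on $\cY_m$, and they are indexed by a finite set which does not depend on $m$. Let $\mathcal C\subset D(\cY_m)$ be the triangulated subcategory generated by them and $\rho^*\cF$. Apply Lemma~\ref{exact} to the internal Hom between any two of these generators. It shows that for large $m$ the restriction functor $\mathcal C\to D(\cX_m)$ is fully faithful.

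By Lemma~\ref{devissage}\,(2), the restriction of $\rho^*\cF$ to $\cX_m$ is generated by the objects \eqref{gens}. By full faithfulness, the same holds for $\rho^*\cF$ on $\cY_m$. Now apply $\rho_*$. By Lemma~\ref{push}, it sends $\rho^*\cF$ to $\cF$, and it sends \eqref{gens} into $\cT_\delta\otimes\cL^k$.
\end{proof}

Let $\kk=\C$. We recall from \cite{EHS,E} that $\cA_\delta$ is an increasing union of highest weight categories $\cA_\delta^l$ with finitely many simple objects. The tilting objects of $\cA^l_\delta$ are the summands of sums of mixed tensor powers with at most $l$ factors. For $m\gg l$ there is an exact faithful functor from $\cA_\delta^l$ to $GL(m|n)$-modules, which on tilting objects is evaluation at $V=\C^{m|n}$. Together with Corollary~\ref{til}, the first two facts give
$$D^b(\cA_\delta)\simeq K^b(\uRep(GL_\delta))\simeq\cT_\delta .$$

\begin{coro}\label{pure}
Under this equivalence, $\cA_\delta$ consists of those $\cF\in\cD_\delta$ such that, for all large $m$ and all $j$, the module $H^j(\cF_m)$ has no $z$-weight other than $j$.
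\end{coro}

\begin{proof}
Suppose that $\cF$ satisfies the condition. Then the $z$-weights of $\cF_m$ are bounded independently of $m$. Let $\cF^{(k)}\otimes\cL^k$, with $\cF^{(k)}\in\cT_\delta$, be its components in Theorem~\ref{main}. The $z$-weights of the $k$-th component lie within a bounded distance of $-kn$, so different components cannot cancel when $m$ is large. For $k\ne0$ we get $\cF^{(k)}_m=0$ for all large $m$, and hence $\cF^{(k)}=0$. Thus $\cF\in\cT_\delta$.

Now let $\cF\in\cT_\delta$ correspond to a complex $T^\bullet$ over $\uRep(GL_\delta)$. The part of $z$-weight $w$ of $\cF_m$ is that of the complex $T^\bullet(V)$, shifted by $[-w]$. So the condition says that $T^\bullet(V)$ is exact outside degree zero for large $m$. This means that $T^\bullet$ lies in $\cA_\delta$.
\end{proof}

\begin{example}
The locus $\dim H^0\ge a$ in $\cP_\delta$ is Cohen--Macaulay \cite{HE}, so its structure sheaf lies in $\cD_\delta$. By Theorem~\ref{main}, in any characteristic, the determinantal varieties with a given corank and a given $\delta$ are all resolved by one finite iterated cone of objects $\cL^k\otimes\Lambda^\alpha(\cV)\otimes\Lambda^\beta(\cV)^\vee$, independent of the size of the matrix. For $\delta=0$ and $a=2$, the Gulliksen--Neg\aa rd complex \cite{GN} shows that the components are $\cO$, $C\otimes\cL[2]$ and $\cL^2[4]$. Here $C=[\cO\to\cV\otimes\cV^\vee\to\cO]$ is formed from the cup and the cap and is centred in degree zero.
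\end{example}

\section{Kac modules and highest weight vectors}

In this section $\kk=\C$, and we fix $m,n\ge1$. Our aim is to find $G=GL(m|n)$ inside $\cP_\delta$.

Let $V=V_0\oplus V_1=\C^{m|n}$ and $\mathfrak{gl}_{m|n}=\g_{-1}\oplus\g_0\oplus\g_1$, where $\g_{-1}=\Hom(V_0,V_1)=H_m$ and $\g_1=\Hom(V_1,V_0)$. Let $P\subset G$ be the subgroup with even part $G_0$ and Lie superalgebra $\g_0\oplus\g_1$. Modules are rational, and the parity of a weight vector is that of its $z$-weight. The coinduction functor $I=\Coind_P^G$ is exact. The Kac module with highest weight $\lambda$ is $K_\lambda\cong I(L(\lambda)\otimes\Lambda^{mn}\g_{-1})$.

Let $\cP^{\le m}\subset\cP_\delta$ be the open substack where $\dim H^0\le m$. It is the image of $H_m$. Let $i:\cZ\to\cP^{\le m}$ be the closed substack whose preimage in $H_m$ is the origin. Its objects are locally isomorphic to $V_0\oplus V_1[-1]$. The automorphisms of this complex form $G_0$, and its homotopies form $\g_1$. So $\cZ=[B^2\g_1/G_0]$, where $\g_1$ is viewed as an ordinary vector group. Let $h:\cZ\to BG_0$ be the projection and $s$ its obvious section. Let $D_\cZ\subset D(\cP^{\le m})$ consist of the objects which vanish outside $\cZ$.

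\begin{lemma}\label{stratum}
There is a symmetric monoidal equivalence $M\mapsto\widetilde M$ from the bounded derived category of finite-dimensional $P$-modules to the category of perfect complexes on $\cZ$. It sends $V$ to $i^*\cV$ and $\Coind_{G_0}^P\C$ to $s_*\cO$. For a module $M$, the complex $s^*\widetilde M$ is $M$ with its part of $z$-weight $j$ placed in degree $j$.
\end{lemma}

\begin{proof}
In characteristic zero, $A=h_*\cO$ is the free commutative dg algebra $S(\g_1^*[-2])$ in $G_0$-modules \cite[\S2.2]{To}. The functor $N\mapsto h^*N\otimes_{h^*A}\cO$ on equivariant dg $A$-modules is symmetric monoidal. It is fully faithful on the subcategory generated by the modules $A\otimes L(\nu)$. The cohomology sheaves of a perfect complex on $\cZ$ come from $BG_0$, so this subcategory is equivalent to the category of all perfect complexes.

Grade a $P$-module $M$ by $z$-weight, and give $A\otimes M$ the differential $\sum_a y_a^*\otimes y_a$, where $(y_a)$ is a basis of $\g_1$. Let $\widetilde M$ be the corresponding complex on $\cZ$. This construction is exact and symmetric monoidal, and $s^*\widetilde M$ is as stated. Moreover $\RHom(\widetilde M,\widetilde N)=(A\otimes\Hom_\C(M,N))^{G_0}$ is the relative Chevalley--Eilenberg complex computing $\Ext^*_P(M,N)$. The image contains all $h^*L(\nu)$ up to shift, so we obtain an equivalence. The functor $s_*$ preserves perfect complexes, because the fibre of $s$ is $B\g_1$. By uniqueness of right adjoints it corresponds to $\Coind_{G_0}^P$.

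Both $\widetilde V$ and $i^*\cV$ have cohomology $h^*V_0$ and $h^*V_1$ in degrees $0$ and $1$. They are therefore classified by elements of $\Ext^2(h^*V_1,h^*V_0)=(\g_1^*\otimes\g_1)^{G_0}=\C$. The first element is non-zero since $V$ is an indecomposable $P$-module. If the second were zero, the monomorphism $i$ would factor through $h$, which is not a monomorphism. Hence $\widetilde V\cong i^*\cV$.
\end{proof}

For $T\in\uRep(GL_\delta)$, write $T(\cV)$ and $T(V)$ for its images in $D(\cP^{\le m})$ and in $G$-modules. The functor $T\mapsto T(V)$ is full \cite{BS2,CW}. By Lemma~\ref{stratum} and the universal property of Deligne's category, $i^*T(\cV)\cong\widetilde{T(V)}$ naturally in $T$. So for finite-dimensional $P$-modules $M$ there are isomorphisms
\begin{equation}\label{adj}
\Ext^j(T(\cV),i_*\widetilde M)\cong\Ext^j_P(T(V),M)\cong\Ext^j_G(T(V),I(M)),
\end{equation}
natural in $T$ and $M$.

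Let $B\in\uRep(GL_\delta)$ be the Schur functor of the rectangle with $m$ rows and $n$ columns. Then $B(V)$ is simple with highest weight $(n,\dots,n\,|\,0,\dots,0)$ \cite{BR}. This weight is typical, so $B(V)$ is a projective Kac module \cite{Kac}. It is free of rank one over both $\Lambda(\g_{-1})$ and $\Lambda(\g_1)$, and $B(V)\cong I(L)$ for $L=(\det V_1)^{\otimes m}$. Let $u:B(\cV)\to i_*\widetilde L$ correspond to this isomorphism under \eqref{adj}.

\begin{lemma}\label{koszul}
The map $u$ is an isomorphism, and $B(\cV)\otimes B(\cV)^\vee\cong i_*s_*\cO$.
\end{lemma}

\begin{proof}
The pullback of $B(\cV)$ to $H_m=\g_{-1}$ is $B(V)\otimes\cO$, with differential given by the action of the tautological element of $\g_{-1}$. This is the Koszul complex of the origin. Thus both $B(\cV)$ and $i_*\widetilde L$ are sheaves placed in degree $mn$, and both pull back to a sheaf of length one on $H_m$. Since $u\ne0$, it is an isomorphism.

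As a $P$-module, $B(V)$ is induced from the $G_0$-module $L$. Hence $L\otimes B(V)^*\cong\Coind_{G_0}^P\C$. The second claim follows from the projection formula and Lemma~\ref{stratum}.
\end{proof}

\begin{theorem}\label{super}
There is an equivalence $\Theta$ from $D_\cZ$ to the unbounded derived category of rational $GL(m|n)$-modules, such that $\Theta(i_*\widetilde M)\cong I(M)$ for every finite-dimensional $P$-module $M$.
\end{theorem}

\begin{proof}
Consider the objects $Q=B\otimes B^\vee\otimes T$ of $\uRep(GL_\delta)$, where $T$ is a mixed tensor power. Put $\sigma=is$. Over a smooth affine chart, $\sigma$ is a $\g_1$-gerbe over a closed subscheme. It has finite cohomological dimension, and so satisfies the projection formula for unbounded complexes. By Lemma~\ref{koszul}, for $\cF\in D_\cZ$ we get
$$\RHom(Q(\cV),\cF)\cong\big(\sigma^*T(\cV)^\vee\otimes\sigma^*\cF\big)^{G_0}.$$
This functor of $\cF$ commutes with direct sums. If it vanishes for all $T$, then $\sigma^*\cF=0$, because every simple $G_0$-module occurs in some $T(V)$. A complex on $H_m$ which is supported at the origin and has zero fibre there is zero. So the $Q(\cV)$ are compact generators of $D_\cZ$.

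By \eqref{adj} and Lemma~\ref{koszul}, $\Ext^j(T(\cV),B(\cV))\cong\Ext^j_G(T(V),B(V))$ for every $T\in\uRep(GL_\delta)$. These groups vanish for $j\ne0$. By naturality and the choice of $u$, the isomorphism for $j=0$ sends $f(\cV)$ to $f(V)$ for each $f:T\to B$. So both Hom spaces are the same quotient of $\Hom(T,B)$. By duality this remains true with $B$ replaced by $B\otimes T'$. Hence the $Q(\cV)$ have no extensions in non-zero degree, and they form a category isomorphic to the category $\mathcal Q$ of the $G$-modules $Q(V)$. By Keller's theorem \cite{Ke}, the functor $\Theta:\cF\mapsto\RHom(Q(\cV),\cF)$ is an equivalence from $D_\cZ$ to the derived category of right $\mathcal Q$-modules.

The modules $Q(V)$ are finite-dimensional and projective. Any finite-dimensional $G$-module $N$ is a subquotient of a sum of mixed tensor powers. Tensoring with a projective module splits exact sequences, so $B(V)\otimes B(V)^*\otimes N$ is a summand of a sum of modules $Q(V)$. It maps onto $N$. Therefore right $\mathcal Q$-modules are the same as rational $G$-modules. Finally, $\Theta(i_*\widetilde M)\cong I(M)$ by \eqref{adj}.
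\end{proof}

For a dominant integral weight $\lambda$, let $\cK_\lambda=i_*\widetilde M$ with $M=L(\lambda)\otimes\Lambda^{mn}\g_{-1}$. This is a shift of an irreducible vector bundle on $\cZ$. For $\lambda_{pq}=(p,\dots,p\,|\,{-q},\dots,-q)$ it is a shift of the line bundle $\det(H^0)^{p-n}\otimes\det(H^1)^{m-q}$. The projection formula and the tensor identity for $I$ give $\Theta(\cK_\lambda\otimes\cV^{rt})\cong K_\lambda\otimes V^{\otimes r}\otimes(V^*)^{\otimes t}$. Combining this with \cite[\S\S4,\,6]{RS2}, we obtain the following.

\begin{coro}
Let $p,q\in\Z$ with $p-q\le-m$ or $p-q\ge n$, and put $\cM=\cK_{\lambda_{pq}}\otimes\cV^{rt}$ on $\cP^{\le m}$.
\begin{enumerate}
\item $\Ext^j(\cM,\cM)=0$ for $j\ne0$, and $\End(\cM)$ is a quotient of $\mathscr B_{2,r,t}$. It is all of $\mathscr B_{2,r,t}$ if $r+t\le\min\{m,n\}$.
\item $\Hom(\cK_\lambda,\cM)$ is the space of highest weight vectors of weight $\lambda$ in $M^{rt}_{pq}$. For $r+t\le\min\{m,n\}$, the non-zero spaces of this form are the cell modules of $\mathscr B_{2,r,t}$.
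\end{enumerate}
\end{coro}

\section{Self-dual complexes and Brauer algebras}

In this section we carry sections~3 and 4 over to Brauer algebras. Let $\kk=\C$ and $\varepsilon=\pm$, and write $S^+=S^2$ and $S^-=\Lambda^2$. Assume that $\delta\ge0$, and that $\delta$ is even if $\varepsilon=-$.

Let $\cP^\varepsilon_\delta$ be the stack of pairs $(U,b)$, where $U$ is a perfect complex of rank $\delta$ and amplitude in $[-1,1]$, and $b:S^\varepsilon U\to\cO$ induces an isomorphism $U\cong U^\vee$. Again $\cV$ denotes the universal complex. Let $\cD^\varepsilon_\delta$ be the category of bounded perfect complexes on $\cP_\delta^\varepsilon$.

Let $\rho:\cY^\varepsilon_m\to\cP^\varepsilon_\delta$ classify a bundle $E$ of rank $m$, a map $\psi:E^\vee[-1]\to U$, and a null-homotopy of $\psi^*b$. The form $\psi^*b$ is a point of $S^{-\varepsilon}(E)[2]$. So $\cY^\varepsilon_m$ is an $S^{-\varepsilon}(E)$-gerbe over the stack of maps $\psi$, and $\rho$ is smooth. Let $\cX_m^\varepsilon\subset\cY_m^\varepsilon$ be the open substack where $\psi$ is surjective on $H^1$ of every fibre.

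Algebraic surgery \cite[\S2.4]{C} is an involution on the space of self-dual complexes equipped with a map $W\to U$ and a null-homotopy of the restricted form. It replaces $U$ by $U'=\mathrm{cone}(W\to\mathrm{fib}(U\to W^\vee))$ and $W$ by $W^\vee[-1]$. For $W=E^\vee[-1]$, the complex $U'$ is a vector bundle exactly on $\cX_m^\varepsilon$. Hence $\cX^\varepsilon_m$ classifies $\varepsilon$-symmetric bundles $F$ of rank $N=\delta+2m$ with a map $d:E\to F$ satisfying $d^*d=0$, and on it $\cV=[E\to F\to E^\vee]$. In other words,
$$\cX_m^\varepsilon=[J(m,N)/\Gamma],$$
where $J(a,N)$ is the scheme of maps $d:\C^a\to\C^N$ with $d^*d=0$, and $\Gamma$ is $GL_m\times O_N$ or $GL_m\times Sp_N$.

\begin{lemma}\label{selfdual}
\begin{enumerate}
\item If $\cG$ is perfect on $\cY^\varepsilon_m$ with amplitude in $[-a,\infty)$, then $H^i(\cY^\varepsilon_m,\cG)\cong H^i(\cX^\varepsilon_m,\cG)$ for $i<m-a$.
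\item $\rho_*\cO=\cO$, and $\rho_*(E^{\otimes r}\otimes(E^\vee)^{\otimes t})$ has a finite filtration whose quotients are summands of finite sums of objects $\cV^{\otimes j}[-i]$ with $0\le j\le i\le r$.
\end{enumerate}
\end{lemma}

\begin{proof}
The maps of rank $j$ in $J(a,N)$ form a set of dimension $j(N-j)-\dim S^\varepsilon\C^j+ja$. If $N\ge2a$, this increases with $j$ for $j\le a$. So $J(a,N)$ is a complete intersection of dimension $aN-\dim S^\varepsilon\C^a$. Thus $\cY_m^\varepsilon$ has a smooth cover by the Cohen--Macaulay schemes $J(m',N')\times\Hom(\C^{m'},\C^m)$, where $N'=\delta+2m'$. The complement of $\cX_m^\varepsilon$ is the locus where $d$ and $\psi^*$ kill a common line. Its codimension is at least
$$\dim J(m',N')-\dim J(m'-1,N')+m-(m'-1)\ \ge\ \delta+m+1.$$
Now (1) follows as in Lemma~\ref{depth}.

The direct image of $\cO$ along the gerbe is filtered by the $\Lambda^l(S^{-\varepsilon}E^\vee)[-l]$. As in Lemma~\ref{push}, the functions on the stack of maps $\psi$ are $\bigoplus_jS^j(E^\vee\otimes\cV[-1])$. After tensoring with $E^{\otimes r}\otimes(E^\vee)^{\otimes t}$, only the terms with $j+2l=r-t$ have $GL_m$-invariants. This proves (2).
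\end{proof}

Recall that $\uRep(O_\delta)$ and $\uRep(Sp_\delta)$ are the Karoubian symmetric monoidal categories freely generated by an object of dimension $\delta$ with a symmetric, respectively skew-symmetric, self-duality \cite{D}.

\begin{theorem}\label{osp}
The complex $\RHom(\cV^{\otimes r},\cV^{\otimes r})$ on $\cP_\delta^\varepsilon$ is the Brauer algebra $\mathscr B_r(\varepsilon\delta)$, placed in degree zero. Evaluation at $\cV$ gives an equivalence
$$K^b(\uRep(Sp_\delta))\simeq\cD^-_\delta .$$
It identifies $K^b(\uRep(O_\delta))$ with a full subcategory $\cT^+_\delta$ of $\cD^+_\delta$, and there is an orthogonal decomposition $\cD^+_\delta=\cT^+_\delta\oplus(\cT^+_\delta\otimes\det\cV)$.
\end{theorem}

\begin{proof}
By Lemma~\ref{selfdual}, each $H^i(\cP^\varepsilon_\delta,\cV^{\otimes r})$ can be computed on $\cX_m^\varepsilon$ for large $m$. Write $E=\C^m$ and $F=\C^N$ for the fibres. The Koszul resolution of $\C[J(m,N)]$ gives the complex
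$$C_r=\Big(\Lambda(S^\varepsilon E)\otimes S(E\otimes F)\otimes(E[1]\oplus F\oplus E^*[-1])^{\otimes r}\Big)^\Gamma,$$
where the Koszul generators $\xi\in S^\varepsilon E$ have degree $-1$. For $m\gg r$, the two fundamental theorems of invariant theory show that complete contractions form a basis of $C_r$. A factor $E^*$ can come only from one of the $r$ tensor legs. So each connected component of a contraction joins exactly two legs. Hence $C_r$ is a sum of copies of $C_2^{\otimes r/2}$, one for each perfect matching of the legs.

The complex $C_2$ has the following basis. In degree $0$ there are the contractions of $F\otimes F$, $E\otimes E^*$ and $E^*\otimes E$. In degree $1$ there are the two contractions through one copy of $d$, and the contraction through $\xi$. In degree $2$ there is the contraction through $d^*d$. Up to sign, the differential sends the last two elements of degree $0$ to the first two of degree $1$, and it sends the third element of degree $1$ to the element of degree $2$. So the cohomology of $C_2$ is one-dimensional and is spanned by the copairing of $\cV$. It follows that $H^*(\cP^\varepsilon_\delta,\cV^{\otimes r})$ lies in degree zero and has the perfect matchings as a basis. As in section~3, this proves the first claim and the full faithfulness of evaluation.

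Let $\varepsilon=+$. Then $\det\cV=\det F$ has order two. After taking $GL_m$-invariants, at most $r$ factors $F$ occur in the complex above. So $\cV^{\otimes r}\otimes\det\cV$ has no cohomology on $\cX_m^+$ when $N>r$. This proves the orthogonality.

It remains to prove generation. Let $\cF\in\cD^\varepsilon_\delta$ and $\delta'=\lfloor\delta/2\rfloor$. Consider the map $\cP_{\delta'}\to\cP^\varepsilon_\delta$ sending $U$ to the sum of the hyperbolic complex $U\oplus U^\vee$ and $\cO^{\delta-2\delta'}$. It identifies the diagonal torus of $GL_{m+\delta'}\times GL_m$ with a maximal torus of $\Gamma$. By Lemma~\ref{tower}, there is an $e$ such that, for large $m$, every weight $(\lambda\,|\,\mu)$ of the fibre of $\cF$ at the origin of $J(m,N)$ lies in $\Omega_e$. The weight $(-\lambda\,|\,\mu)$ is conjugate to it under $\Gamma$, and so also lies in $\Omega_e$. For $m>2e$ this forces $\|(\lambda\,|\,\mu)\|\le e$.

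A simple $\Gamma$-module with such weights is a summand of a tensor product of at most $e$ copies of $E$, $E^*$ and $F$, possibly twisted by $\det F$. The first step in the proof of Lemma~\ref{devissage} applies to $\cX^\varepsilon_m$, with the grading given by the centre of $GL_m$. Also, $F$ is generated by $\cV$, $E$ and $E^\vee$. So the restriction of $\cF$ to $\cX_m^\varepsilon$ lies in the thick subcategory generated by the objects
$$(\det\cV)^k\otimes\cV^{\otimes j}\otimes E^{\otimes r}\otimes(E^\vee)^{\otimes t},\qquad k\in\{0,1\},\quad j+r+t\le e,$$
where $k=0$ suffices if $\varepsilon=-$.

Since $\Gamma$ is linearly reductive, a perfect complex on $\cX_m^\varepsilon$ has no cohomology above its amplitude. With Lemma~\ref{selfdual} in place of Lemmas~\ref{depth} and \ref{push}, the proof of Lemma~\ref{exact} therefore applies. It shows that, for large $m$, restriction from $\cY^\varepsilon_m$ to $\cX^\varepsilon_m$ is fully faithful on the thick subcategory generated by these objects and $\rho^*\cF$. Hence $\rho^*\cF$ lies in the thick subcategory generated by these objects. Applying $\rho_*$ and Lemma~\ref{selfdual}\,(2) shows that $\cF$ lies in the thick subcategory generated by the $(\det\cV)^k\otimes\cV^{\otimes j}$, as required.
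\end{proof}

\end{document}
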